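\documentclass[10pt,a4paper]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title{Normal forms of non-degenerate second-order superintegrable systems\\ in every dimension}
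\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Non-degenerate second-order superintegrable systems are classified up to local isometry, in every dimension $n\geq2$ and every signature. The normal forms are explicit. They are labelled by commutative Frobenius algebras of dimension $n+2$ with two linear forms. This extends the known classifications in dimensions two and three, and it shows that the abundance hypothesis of \cite{KSV1,KSV2} always holds. In Riemannian signature there are exactly $n+3$ St\"ackel classes.
\end{abstract}

\begin{center}\footnotesize MSC 2020 classes: 37J35, 70H06, 53B20, 13H10\end{center}

\section{Introduction}

Let $(M,g)$ be a connected manifold of dimension $n\geq2$ with a metric of arbitrary signature. All considerations are local. We work either over $\K=\R$ with smooth objects, or over $\K=\C$ with holomorphic ones. A function $V$ on $M$ defines the Hamiltonian $H_V=\frac12g(p,p)+V$, where $T^*M$ and $TM$ are identified through $g$.

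\begin{definition}\label{def:si}
$H_V$ is \emph{second-order superintegrable} if it has $2n-1$ integrals $\frac12K_\alpha(p,p)+W_\alpha$, one of them $H_V$ itself, that are functionally independent. This means that their differentials are linearly independent on a dense subset of $T^*M$.
\end{definition}

\noindent The function $\frac12K(p,p)+W$ is an integral precisely when $K$ is a Killing tensor and $dW=K(\grad V,\cdot)$. If such a $W$ exists, then $K$ and $V$ are called \emph{compatible}.

Superintegrability enters Lie's problem on surfaces with a projective vector field \cite{BMM,Mat,MV1,MMS} as its exceptional case. The list of normal forms of Manno and Vollmer \cite{MV1} has one entry, (C.10), with three independent Killing tensors. It consists of metrics projectively equivalent to
\begin{equation}\label{eq:MV}
 g_1=(x+y^2)\,dx\,dy\,,
\end{equation}
and it was studied further in \cite{MV2}. The Killing tensors of $g_1$ are compatible with a four-dimensional space of potentials, so that $g_1$ carries a \emph{non-degenerate} system in the sense of Definition~\ref{def:nd} below. The harmonic oscillator and the Smorodinsky--Winternitz potentials are other examples.

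The description of all superintegrable systems is named as the ultimate goal of the subject in \cite[\S3.2]{BMMT}. Its most studied part, which is the object of the programmes of Kalnins, Kress and Miller \cite{KKM} and of Kress, Sch\"obel and Vollmer \cite{KSV1,KSV2}, is the following.

\begin{problem}\label{pbl}
Find mutually non-isometric normal forms for the non-degenerate second-order superintegrable systems, in arbitrary dimension and with no assumption on the metric.
\end{problem}

\noindent Theorem~\ref{thm:nf} solves this problem.

\paragraph{Structure of the paper.}
The rest of the introduction fixes the terminology and describes the normal forms. Section~\ref{sec:problem} reviews earlier work and states the results. In Section~\ref{sec:structure} we show that a system is determined by finitely many invariants at one point. Section~\ref{sec:nf} turns these invariants into an algebra and proves Theorems~\ref{thm:nf} and~\ref{thm:abundant}. The remaining statements are proved in Section~\ref{sec:rest}.

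\subsection{Non-degenerate potentials, abundance and St\"ackel equivalence}

\begin{definition}\label{def:nd}
A \emph{non-degenerate family} on $(M,g)$ is a vector space $\cV$ of functions, containing the constants, such that:
\begin{enumerate}[label=(N\arabic*),nosep]
 \item at every point $o$, the map $V\mapsto(V,dV,\Delta V)(o)$ is an isomorphism $\cV\to\K\oplus T_o^*M\oplus\K$;
 \item there is a $(1,2)$-tensor field $\mathsf T$ with $\nabla^2V=dV\circ\mathsf T+\frac1n(\Delta V)\,g$ for all $V\in\cV$.
\end{enumerate}
The pair $(g,\cV)$ is a \emph{non-degenerate second-order superintegrable system}, or briefly a \emph{system}, if there are Killing tensors $K_1=g,K_2,\dots,K_{2n-1}$, compatible with all $V\in\cV$, whose integrals are functionally independent for at least one $V\in\cV$. An \emph{isomorphism} of systems is an isometry that identifies the families.
\end{definition}

\noindent This is the usual notion \cite{KKM,KSV1}. If the $K_\alpha$ form an irreducible set of endomorphisms, then near a generic point all compatible potentials satisfy an equation (N2). They form a space of dimension at most $n+2$, and (N1) is the case of equality \cite{KSV1}.

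A system is \emph{abundant} if the Killing tensors compatible with all of $\cV$ form a space of dimension $n(n+1)/2$. For $n\geq3$ this exceeds the number $2n-1$ required by the definition.

For $U\in\cV$, positive if $\K=\R$ and nowhere zero if $\K=\C$, the pair $(Ug,U^{-1}\cV)$ is again a system, called a \emph{St\"ackel transform} \cite{KKM}. \emph{St\"ackel equivalence} is the equivalence relation on germs of systems generated by isomorphisms, St\"ackel transforms, and moving the base point within a connected system.

\subsection{Frobenius algebras and their metrics}\label{sec:models}

Algebras are finite-dimensional, commutative and associative, with unit $\one$. A \emph{Frobenius form} on an algebra $\cA$ is a linear form $\ep$ such that $\ip uv=\ep(uv)$ is non-degenerate. An algebra that has one is a \emph{Frobenius algebra}, or Gorenstein algebra.

\begin{definition}
A \emph{triple} $(\cA,\ep,\eta)$ consists of an algebra $\cA$ of dimension $n+2$, a Frobenius form $\ep$ and a further linear form $\eta$. It is \emph{pointed} if $\ep(\one)=0$ and $\eta(\one)=1$. The \emph{normal form} of a triple is
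\begin{equation}\label{eq:nf}
 M=\{X\in\cA^\times:\ \ep(X^2)=0,\ \eta(X^{-2})=1\},\qquad
 g=\ep(dX^2),\qquad
 \cV=\{\varphi(X^{-2}):\ \varphi\in\cA^*\}.
\end{equation}
\end{definition}

\noindent Define $N\in\cA$ by $\eta=\ip N\cdot$. The gradients of the two equations of $M$ are multiples of $X$ and $NX^{-3}$. These vectors span a non-degenerate plane, since $\ip XX=0$ and $\ip X{NX^{-3}}=1$. Thus $M$ is an $n$-manifold and $g$ is a metric. Its signature is $(r,s)$ if that of $\ip\cdot\cdot$ is $(r+1,s+1)$.

For a pointed triple, $\one\in M$ is the base point. Any point $X_0\in M$ can be moved there, because multiplication by $X_0$ is an isomorphism onto \eqref{eq:nf} from the normal form of the pointed triple
\begin{equation}\label{eq:move}
 \big(\cA,\ \ep(X_0^2\,\cdot),\ \eta(X_0^{-2}\,\cdot)\big).
\end{equation}
On the cone $\ep(X^2)=0$, the map $X\mapsto\sqrt U\,X$ multiplies $\ep(dX^2)$ by $U$, for any function $U$. Hence, on an arbitrary local section of this cone, \eqref{eq:nf} reads
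\begin{equation}\label{eq:section}
 g=\eta(X^{-2})\,\ep(dX^2),\qquad V=\varphi(X^{-2})/\eta(X^{-2}).
\end{equation}

\begin{example}
Let $\cA=\R[t]/(t^4)$. Let $\ep$ be $-\frac13$ times the coefficient of $t^3$, and let $\eta$ be $\frac13$ times the coefficient of $t^2$. For $X=1+yt-\frac32xt^2+\frac32xyt^3$ we have $\ep(X^2)=0$, $\ep(dX^2)=dx\,dy$ and
\[
 X^{-2}=1-2y\,t+3(x+y^2)\,t^2-4(3xy+y^3)\,t^3 .
\]
So \eqref{eq:section} is the metric \eqref{eq:MV}, on the region $x+y^2>0$. The automorphisms $t\mapsto ct$ of $\cA$ act by $(x,y)\mapsto(c^2x,cy)$. They give the flow of the projective vector field $2x\partial_x+y\partial_y$ of \cite{MV1}.
\end{example}

\section{The classification problem}\label{sec:problem}

\subsection{State of the art}

In dimension two the subject goes back to Koenigs, and the complex systems are classified \cite{KKM}. For conformally flat metrics in dimension three, Kalnins, Kress and Miller proved that every system is abundant, a result known as the ``$5\Rightarrow6$ theorem''. Capel and Kress \cite{CK} completed the complex classification in that case by Gr\"obner basis computations. In both dimensions, every such system is St\"ackel equivalent to one of constant curvature, and all St\"ackel classes arise as limits of the so-called generic system on the sphere \cite{KMS,CKP}.

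The closest work in arbitrary dimension is that of Kress, Sch\"obel and Vollmer \cite{KSV1,KSV2}. They showed that \emph{abundant} systems are conformally flat, and they reduced their classification to a quadratic equation for a cubic form. Abundant systems have since been related to affine hypersurfaces by Cort\'es and Vollmer \cite{CV}, and on flat spaces to an associative product on the tangent bundle by Vollmer \cite{Vo}. To our knowledge, the following questions have remained open.
\begin{enumerate}
 \item Is every system abundant? Can its metric fail to be conformally flat?
 \item What are the systems in dimension $n\geq4$, and when are two of them isomorphic or St\"ackel equivalent?
 \item Do the statements on constant curvature and on limits persist in higher dimension?
\end{enumerate}

\subsection{Main results of this paper}

\begin{theorem}\label{thm:nf}
Let $n\geq2$.
\begin{enumerate}[label=(\roman*),nosep]
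 \item The normal form \eqref{eq:nf} of every pointed triple is a system near $\one$.
 \item The germ of any system at any point is isomorphic to the germ at $\one$ of the normal form of a pointed triple. This triple is unique up to isomorphism.
\end{enumerate}
\end{theorem}

\noindent The proof does not use that the integrals are quadratic. Call a non-degenerate family \emph{polynomially superintegrable} if there are functions $F_1,\dots,F_{2n-1}$ on $T^*M\times\cV$, polynomial in $(p,V)$, which are integrals of $H_V$ for every $V$ and functionally independent for at least one $V$. Systems have this property, because the $W_\alpha$ can be chosen linear in $V$. The next theorem answers the first question.

\begin{theorem}\label{thm:abundant}
Every polynomially superintegrable non-degenerate family is a system. Every system is abundant and conformally flat. In suitable local coordinates, all trajectories of all $H_V$, $V\in\cV$, lie on plane conics or lines.
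\end{theorem}

\begin{theorem}\label{thm:staeckel}
Two pointed triples give St\"ackel equivalent systems if and only if there are an algebra isomorphism $\psi:\cA\to\cA'$ and a unit $u\in\cA$ with $\ep'\circ\psi=\ep(u^2\,\cdot)$. Over $\C$, the St\"ackel classes in dimension $n$ are in bijection with the isomorphism classes of Frobenius algebras of dimension $n+2$.
\end{theorem}

\begin{theorem}\label{thm:riem}
A Riemannian system of dimension $n$ is St\"ackel equivalent to exactly one of the following $n+3$ systems. The letters $c,c_i,\omega$ denote real parameters, and $\gamma$ is a complex one.
\begin{enumerate}[label=(\Alph*)]
 \item The generic system on the sphere $x_0^2+\dots+x_n^2=1$:
 \[ V=c+\sum_{i=0}^n\frac{c_i}{x_i^2}\,. \]
 \item On the hyperbolic space $x_1^2+\dots+x_{n-1}^2+\operatorname{Re}\zeta^2=-1$ in $\R^{n-1}\times\C$:
 \[ V=c+\sum_{i=1}^{n-1}\frac{c_i}{x_i^2}+\operatorname{Re}\frac{\gamma}{\zeta^2}\,. \]
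 \item On Euclidean space, for $m\in\{0,\dots,n\}$:
 \[ V=c+\sum_{i\leq m}\big(4\omega x_i^2+c_ix_i\big)+\sum_{i>m}\Big(\omega x_i^2+\frac{c_i}{x_i^2}\Big). \]
\end{enumerate}
\end{theorem}

\noindent Two corollaries answer the third question.

\begin{corollary}\label{cor:cc}
Every complex system, and every real system of non-neutral signature, is St\"ackel equivalent to one of constant curvature. For $n\geq3$, the normal form of a pointed triple has constant curvature near $\one$ if and only if $\eta:\cA\to\K$ is an algebra homomorphism.
\end{corollary}

\noindent We say that germs of systems converge if their invariants at the base point, defined in Proposition~\ref{prop:structure}, converge in suitable orthonormal frames. The metrics and potentials then converge in normal coordinates, see Section~\ref{sec:closure}.

\begin{corollary}\label{cor:limits}
For $n\leq11$, every complex system is a limit of systems St\"ackel equivalent to the generic system on the sphere. For every $n\geq12$ this is false.
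\end{corollary}

\begin{remark}
Over $\C$ there are $1,1,1,2,3,6$ local Frobenius algebras of dimension $1,\dots,6$, see the table in \cite{Po}. Theorem~\ref{thm:staeckel} therefore gives $6$, $10$ and $20$ St\"ackel classes for $n=2,3,4$. The first two numbers agree with the known classifications \cite{KKM,CK}. For $n\geq6$ there are continuous moduli, because each smooth plane cubic defines a Frobenius algebra of dimension $8$ by apolarity.
\end{remark}

\begin{remark}
Families that violate (N1) or (N2), such as the Kepler--Coulomb family in dimension $n\geq3$, are outside Problem~\ref{pbl} and are not classified here.
\end{remark}

\section{The structure equations}\label{sec:structure}

\begin{notation}
From now on $x,y,z,w$ are tangent vectors. For a symmetric bilinear form $b$ we write $b_{xy}=b(x,y)$, and $bx$ is the vector with $g(bx,y)=b_{xy}$. For a symmetric cubic form $a$, the vector $a_{xy}$ is defined by $g(a_{xy},z)=a(x,y,z)$. We put
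\[
 (b\wedge g)(x,y)=b_{xx}g_{yy}+b_{yy}g_{xx}-2b_{xy}g_{xy},\qquad
 [a](x,y)=g(a_{xx},a_{yy})-g(a_{xy},a_{xy}),
\]
and $S(x,y)=g(R(x,y)y,x)$. The function $S$ determines the curvature tensor $R$.
\end{notation}

\subsection{Method}

This section proves the following statement.

\begin{proposition}\label{prop:structure}
A polynomially superintegrable non-degenerate family canonically determines a symmetric cubic form $a$, a symmetric bilinear form $b$ and a function $\kappa$ on $M$, which satisfy
\begin{align}
 [a]+b\wedge g&=0,\label{eq:S1}\\
 S&=-(3b+4\kappa g)\wedge g,\label{eq:S2}\\
 (\nabla_ya)(x,x,x)&=-g(a_{xx},a_{xy})+8b_{xy}g_{xx}-4b_{xx}g_{xy}+12\kappa\,g_{xx}g_{xy}.\label{eq:S3}
\end{align}
The germ of $(g,\cV)$ at a point $o$ is determined up to isomorphism by the values of $g,a,b,\kappa$ on $T_oM$.
\end{proposition}

\noindent For abundant systems, equations of this kind were obtained in \cite{KSV1,KSV2} by prolonging the Killing equation. That method needs a compatible Killing tensor with any prescribed value at a point.

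We argue differently. By (N1) and (N2), every point of $M$ is an equilibrium of some $V\in\cV$ at which all $n$ frequencies coincide. Superintegrability forces the Birkhoff normal form there to be a function of its quadratic part, and the terms of degree four yield the equations. The use of small oscillations as an obstruction goes back to Bertrand's theorem.

\subsection{The tensors of a non-degenerate family}

The following are the Gauss--Codazzi equations of the affine hypersurface whose coordinates are the non-constant potentials, cf.\ \cite{NS,CV}.

\begin{lemma}\label{la:AB}
For a non-degenerate family there are a symmetric cubic form $A$, a symmetric bilinear form $B$ and functions $\mu_V$ such that, for all $V\in\cV$,
\begin{equation}\label{eq:AB}
 \nabla^2V(x,y)=dV(A_{xy})+\mu_V\,g_{xy},\qquad d\mu_V(x)=-dV(Bx).
\end{equation}
The first equation determines $A$ and $\mu_V$, and the second determines $B$. With $D=\nabla+A$ we have
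\begin{align}
 S+[A]&=\tfrac12B\wedge g,\label{eq:gauss}\\
 (\nabla_xA)(y,x,x)-(\nabla_yA)(x,x,x)&=B_{xx}g_{xy}-B_{xy}g_{xx},\label{eq:codA}\\
 (D_xB)y&=(D_yB)x.\label{eq:codB}
\end{align}
\end{lemma}

\begin{proof}
Start with the symmetric $(1,2)$-tensor $A=\mathsf T$ and with $\mu_V=\frac1n\Delta V$. The first equation of \eqref{eq:AB} holds. By (N1), the only freedom in it is to replace $(A,\mu_V)$ by $(A+g\otimes Z,\ \mu_V-dV(Z))$ for a vector field $Z$.

By (N1), and since $\mu_1=0$, we have $d\mu_V=-dV\circ B+\mu_V\tau$ for an endomorphism field $B$ and a $1$-form $\tau$. The replacement above changes $\tau$ to $\tau-g(Z,\cdot)$, so we may assume $\tau=0$.

The connection $D$ is torsion-free, and $D^2V=\mu_Vg$. Its Ricci identity reads
\[
 -dV\big(g_{yz}Bx-g_{xz}By\big)+\mu_V\big((D_xg)_{yz}-(D_yg)_{xz}\big)=-dV\big(R^D(x,y)z\big).
\]
The values of $dV$ and $\mu_V$ at a point are arbitrary. Hence $Dg$ is totally symmetric, which means that $g(A_{xy},z)$ is totally symmetric. As $n\geq2$, this property is destroyed by any $Z\neq0$, and uniqueness follows. We also obtain
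\[
 \big(R(x,y)+[A_x,A_y]+(\nabla_xA)_y-(\nabla_yA)_x\big)z=g_{yz}Bx-g_{xz}By ,
\]
where $A_x$ is the map $y\mapsto A_{xy}$. In the same way, $d(d\mu_V)=0$ gives the symmetry of $B$ and \eqref{eq:codB}. The skew-adjoint part of the last display gives \eqref{eq:gauss}, and the self-adjoint part gives \eqref{eq:codA}.
\end{proof}

\subsection{Equilibria}

Assume that the family is polynomially superintegrable. Put $\Omega=dF_1\wedge\dots\wedge dF_{2n-1}$, with differentials taken on $T^*M$ for fixed $V$, and
\[
 \mathcal E=\{(o,V)\in M\times\cV:\ dV(o)=0,\ \mu_V(o)\neq0\}.
\]
Call $(o,V)\in\mathcal E$ \emph{good} if the Taylor series of $\Omega$ at the equilibrium $(o,0)\in T^*M$ is non-zero.

\begin{lemma}\label{la:good}
The points $o$ that belong to a good pair are dense in $M$.
\end{lemma}

\begin{proof}
By (N1), the projection $\mathcal E\to M$ is a surjective submersion. For $(o,V)\in\mathcal E$, the Hessian of $V$ at $o$ is $\mu_V(o)g$, which is non-degenerate. So $\mathcal E$ is locally a graph $o=s(V)$ over an open subset of $\cV$.

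Suppose that such a piece of $\mathcal E$ contains no good pair. In a chart of $M$, expand the components of $\Omega$ in monomials in $p$, and let $f(o,V)$ be one of the coefficients. All derivatives of $f$ with respect to $o$, including $f$ itself, vanish on the graph. Differentiating these identities along the graph shows that the first derivatives of $f$ with respect to $V$ have the same property. By induction, all derivatives of $f$ vanish on the graph.

Since $f$ is polynomial in $V$, it follows that $f(o,\cdot)=0$ for all $o$ in the projection of the piece, which is open. There $\Omega$ vanishes for all $p$ and $V$. This contradicts functional independence.
\end{proof}

\noindent Fix a good pair $(o,V)$. We work with Taylor series at $(o,0)$ with complex coefficients. Replacing $p$ by $\sqrt{\mu_V(o)}\,p$ and dividing $H_V$ by $\mu_V(o)$, we may assume $\mu_V(o)=1$. We may also drop the constant $V(o)$.

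Along the geodesic $\sigma(t)=\exp_o(tx)$, put $G=\grad V$ and $\mu=\mu_V$. Equations \eqref{eq:AB} give
\[
 (V\circ\sigma)''=A(\dot\sigma,\dot\sigma,G)+\mu\,g_{xx},\qquad
 G'=A_{\dot\sigma G}+\mu\,\dot\sigma,\qquad \mu'=-B(\dot\sigma,G).
\]
At $t=0$ we have $G=0$, $G'=x$, $G''=A_{xx}$, $\mu'=0$ and $\mu''=-B_{xx}$. In normal coordinates, therefore, $H_V=H_2+h_3+h_4+\cdots$ with
\begin{gather}
 H_2=\tfrac12(g_{pp}+g_{xx}),\qquad h_3=\tfrac16A(x,x,x),\qquad h_4=\tfrac1{24}Q(x,x,x,x)+\tfrac16S(x,p),\notag\\
 Q(x,x,x,x)=2(\nabla_xA)(x,x,x)+g(A_{xx},A_{xx})-B_{xx}g_{xx}.\label{eq:Q}
\end{gather}
Here $Q$ is a symmetric form, and all tensors are evaluated at $o$.

Substitute $x=z+w$ and $p=i(z-w)$. Then $H_2=2g_{zw}$, and the Poisson bracket is
\[
 \{f,h\}=\tfrac i2\big(g(\grad_zf,\grad_wh)-g(\grad_wf,\grad_zh)\big).
\]
A polynomial $f$ of bidegree $(k,l)$ in $(z,w)$ satisfies $\{f,H_2\}=i(k-l)f$. So a formal symplectic transformation brings $H_V$ into Birkhoff normal form $\hat H=H_2+H_4+H_6+\cdots$, with $H_{2k}$ of bidegree $(k,k)$.

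\begin{lemma}\label{la:birkhoff}
$H_4$ is a constant multiple of $g_{zw}^2$.
\end{lemma}

\begin{proof}
On each space of truncated power series, $\{\cdot,H_2\}$ is semisimple, $\{\cdot,\hat H-H_2\}$ is nilpotent, and the two operators commute. Hence every formal integral of $\hat H$ is also an integral of $H_2$.

As the pair is good, the differentials of the $2n-1$ transformed integrals are linearly independent over the fraction field of the ring of power series. Their common kernel is one-dimensional, and it contains the Hamiltonian vector fields of $\hat H$ and $H_2$. Thus $d\hat H\wedge dH_2=0$. The term of lowest degree is $dH_4\wedge dH_2=0$. Contraction with the Euler field gives $2H_4\,dH_2=H_2\,dH_4$, so $H_4/H_2^2$ is constant.
\end{proof}

\subsection{The terms of degree four}

Write $h_3=f_3+f_1+f_{-1}+f_{-3}$, where
\[
 f_3=\tfrac16A(z,z,z),\quad f_1=\tfrac12A(z,z,w),\quad f_{-1}=\tfrac12A(z,w,w),\quad f_{-3}=\tfrac16A(w,w,w).
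\]
The function $\chi=\sum_mf_m/(im)$ satisfies $\{H_2,\chi\}=-h_3$, so its time-one flow removes $h_3$. It follows that $H_4$ is the part of bidegree $(2,2)$ of $h_4+\frac12\{h_3,\chi\}$.

Put $\alpha=g(A_{zz},A_{ww})$ and $\beta=g(A_{zw},A_{zw})$. The second summand contributes
\[
 \frac{\{f_{-3},f_3\}}{3i}+\frac{\{f_{-1},f_1\}}{i}
 =-\frac\alpha{24}+\Big(\frac\alpha8-\frac\beta2\Big)=\frac\alpha{12}-\frac\beta2 .
\]
Moreover $S(x,p)=-4S(z,w)$. Writing the constant of Lemma~\ref{la:birkhoff} as $-16\kappa$, we obtain
\begin{equation}\label{eq:H4}
 \tfrac14Q(z,z,w,w)-\tfrac23S(z,w)+\tfrac1{12}\alpha-\tfrac12\beta=-16\kappa\,g_{zw}^2 .
\end{equation}
For $z=w=x$ this is
\begin{equation}\label{eq:Q2}
 Q(x,x,x,x)=\tfrac53\,g(A_{xx},A_{xx})-64\kappa\,g_{xx}^2 .
\end{equation}
By polarization, $\frac14Q(z,z,w,w)=\frac5{36}(\alpha+2\beta)-\frac{16}3\kappa\,(g_{zz}g_{ww}+2g_{zw}^2)$. Inserting this into \eqref{eq:H4} gives
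\begin{equation}\label{eq:curv}
 S=\tfrac13[A]-4\kappa\,g\wedge g .
\end{equation}
The full trace of \eqref{eq:curv} defines $\kappa$ as a smooth $\K$-valued function on all of $M$. By Lemma~\ref{la:good} and continuity, \eqref{eq:Q2} and \eqref{eq:curv} hold everywhere.

We now define $a$ and $b$ by
\begin{equation}\label{eq:ab}
 A=-3a,\qquad B=-24b-8\kappa g .
\end{equation}
Eliminating $S$ from \eqref{eq:gauss} and \eqref{eq:curv} gives \eqref{eq:S1}, and then \eqref{eq:curv} becomes \eqref{eq:S2}. Equations \eqref{eq:Q} and \eqref{eq:Q2} give
\[
 (\nabla_xA)(x,x,x)=\tfrac13g(A_{xx},A_{xx})+\tfrac12B_{xx}g_{xx}-32\kappa\,g_{xx}^2 .
\]
Differentiate this polynomial identity in $x$ in the direction $y$, and use \eqref{eq:codA}. The result is
\[
 (\nabla_yA)(x,x,x)=\tfrac13g(A_{xx},A_{xy})+B_{xy}g_{xx}-\tfrac12B_{xx}g_{xy}-32\kappa\,g_{xx}g_{xy},
\]
which is \eqref{eq:S3}.

\subsection{End of the proof of Proposition~\ref{prop:structure}}\label{sec:closure}

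Call an expression \emph{universal} if its components in an orthonormal frame are polynomials in those of $a,b,\kappa$, with coefficients depending only on the dimension and signature. We write $\equiv$ for equality modulo universal expressions. By \eqref{eq:S2} and \eqref{eq:S3}, $R$ and $\nabla a$ are universal. We claim that $\nabla b$ and $d\kappa$ are universal too.

Put $C_1=(\nabla_zb)_{yx}-(\nabla_yb)_{zx}$ and $C_2=d\kappa(z)g_{yx}-d\kappa(y)g_{zx}$. The derivative of the full trace of \eqref{eq:S1}, Equation \eqref{eq:codB}, and the Ricci identity applied to \eqref{eq:S3} give, in this order,
\begin{gather}
 d(\tr b)\equiv0,\qquad 3C_1+C_2\equiv0,\label{eq:lin1}\\
 g_{xx}(8C_1+12C_2)-4\big(g_{xy}(\nabla_zb)_{xx}-g_{xz}(\nabla_yb)_{xx}\big)\equiv0.\label{eq:lin2}
\end{gather}
This is a linear system for $(\nabla b,d\kappa)$ with constant coefficients and universal right hand side. It suffices to show that the homogeneous system has only the zero solution.

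For the homogeneous system, the Laplacian of \eqref{eq:lin2} with respect to $x$ gives $2(n+1)C_1+3(n+2)C_2=0$. Together with \eqref{eq:lin1} this implies $C_1=C_2=0$. Thus $d\kappa=0$, and $\Theta=\nabla b$ is totally symmetric. For $z=x$, Equation \eqref{eq:lin2} becomes $g_{xy}\Theta(x,x,x)=g_{xx}\Theta(x,x,y)$. This says that $\Theta(x,x,x)^2/g_{xx}^3$ is constant. Since $n\geq2$, the polynomial $g_{xx}$ is square-free, so $\Theta=0$. The claim follows.

Now fix an orthonormal frame at $o$ and transport it parallelly along the geodesics $\exp_o(tx)$. The components of $(a,b,\kappa)$ solve a universal system of ODEs, so they are determined by their values at $o$. In turn they determine the Jacobi equation, and hence $g$ in normal coordinates. By \eqref{eq:AB} they also determine the linear ODE for $(V,dV,\mu_V)$, whose initial values are arbitrary, and hence $\cV$. All of these depend continuously on the values of $a,b,\kappa$ at $o$. This proves Proposition~\ref{prop:structure}.\qed

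\section{Proof of Theorems~\ref{thm:nf} and~\ref{thm:abundant}}\label{sec:nf}

\subsection{Method}

A \emph{datum} is an $n$-dimensional vector space $T$ with a non-degenerate symmetric bilinear form $g$, symmetric forms $a$ and $b$ satisfying \eqref{eq:S1}, and a number $\kappa$. We show first that data are the same as pointed triples. We then show that the normal form of a pointed triple is a system with exactly the corresponding datum. Proposition~\ref{prop:structure} does the rest.

\subsection{Data and pointed triples}

Given a pointed triple, put
\[
 \kappa=\tfrac12\ip NN,\qquad Y=N-\kappa\one,\qquad T=\ker\ep\cap\ker\eta .
\]
Then $\ip\one\one=\ip YY=0$ and $\ip\one Y=1$, and $T$ is the orthogonal complement of $\one$ and $Y$. Let $g$ be the restriction of $\ip\cdot\cdot$ to $T$, and put $a(x,y,z)=\ep(xyz)$ and $b_{xy}=\ep(xyY)$. For $x,y\in T$, multiplication $L_x$ by $x$ is given by
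\begin{equation}\label{eq:L}
 L_x\one=x,\qquad L_xy=a_{xy}+b_{xy}\one+g_{xy}Y,\qquad L_xY=bx+\gamma(x)\one,
\end{equation}
with some $\gamma\in T^*$. The identity $\ip{x^2}{y^2}=\ip{xy}{xy}$ is \eqref{eq:S1}. Thus $(T,g,a,b,\kappa)$ is a datum.

\begin{lemma}\label{la:algebra}
Every datum arises in this way from a pointed triple, which is unique up to isomorphism. The structure constants of the algebra are polynomials in the components of $a$ and $b$.
\end{lemma}

\begin{proof}
Give $\cA=\K\one\oplus T\oplus\K Y$ the scalar product described above. For any $\gamma\in T^*$, the operators \eqref{eq:L} are self-adjoint. We show that they commute for exactly one $\gamma$.

For vectors in $T$ put $\Phi(x,y,z,w)=\ip{L_xy}{L_zw}$. Then $\Phi(y,z,x,w)-\Phi(x,z,y,w)$ is an algebraic curvature tensor. Its sectional curvature vanishes by \eqref{eq:S1}, so it is zero. Hence the skew-adjoint operator $C=[L_x,L_y]$ satisfies $\ip{CT}T=0$. Also $C\one=0$. It follows that $CY$ is a vector $\omega(x,y)\in T$, and that $Cv=-g(\omega(x,y),v)\one$ for $v\in T$. By \eqref{eq:L},
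\begin{equation}\label{eq:omega}
 \omega(x,y)=a_{x,by}-a_{y,bx}+\gamma(y)x-\gamma(x)y .
\end{equation}

We claim that $\omega(x,y)=\theta(y)x-\theta(x)y$ for some $\theta\in T^*$. For $n=2$ every skew-symmetric bilinear map $T\times T\to T$ has this form. Let $n\geq3$. For $v\in T$ we have
\[
 \ip{[L_z,C]v}v=2\ip{Cv}{L_zv}=-2\,g(\omega(x,y),v)\,g_{zv}.
\]
The Jacobi identity therefore gives, in the symmetric algebra of $T$,
\begin{equation}\label{eq:jacobi}
 z\cdot\omega(x,y)+x\cdot\omega(y,z)+y\cdot\omega(z,x)=0 .
\end{equation}
Apply this to three distinct vectors $e_i,e_j,e_k$ of a basis. Reducing modulo $e_i$ and $e_j$ shows that $\omega(e_i,e_j)=\theta_{ij}e_i-\theta_{ji}e_j$ for some numbers $\theta_{ij}$. The coefficient of $e_i\cdot e_k$ in \eqref{eq:jacobi} then gives $\theta_{ij}=\theta_{kj}$. This proves the claim. By \eqref{eq:omega}, exactly one $\gamma$ makes $\omega$ vanish, and it is polynomial in $a$ and $b$.

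For this $\gamma$, the $L_x$ and the identity generate a commutative algebra of self-adjoint operators. By \eqref{eq:L}, $\one$ is a cyclic vector for it. Hence $L\mapsto L\one$ is a bijection from this algebra onto $\cA$, and it makes $\cA$ an algebra with unit $\one$. Self-adjointness gives $\ip uv=\ep(uv)$ for $\ep=\ip\one\cdot$. With $\eta=\ip{Y+\kappa\one}\cdot$ we obtain a pointed triple with the given datum.

In any pointed triple the $L_x$ commute and $T$ generates the algebra, which proves uniqueness. Finally, $g_{xx}L_Y=L_x^2-L_{a_{xx}}-b_{xx}\mathrm{Id}$ shows that $L_Y$ is polynomial in $a$ and $b$ as well.
\end{proof}

\subsection{The normal forms are superintegrable}

Let $(M,g,\cV)$ be the normal form of a pointed triple. Note that $T_\one M=T$.

\begin{lemma}\label{la:modelAB}
$\cV$ is a non-degenerate family. At the point $\one$ its tensors are $A=-3a$ and $B=-24b-8\kappa g$, where $a,b,\kappa$ belong to the datum of the triple.
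\end{lemma}

\begin{proof}
Consider the $\cA$-valued function $v=X^{-2}$, whose components are the potentials. The acceleration of a geodesic is normal to $M$ and satisfies $\ip{\ddot X}X=-\ip{\dot X}{\dot X}$. Therefore $\ddot X=\lambda X-\ip{\dot X}{\dot X}NX^{-3}$ for a scalar $\lambda$.

At $X=\one$ and $\dot X=x$ we get $\dot v=-2x$ and $\ddot v=6x^2-2\ddot X$. By \eqref{eq:L}, $\ddot v=6a_{xx}+8g_{xx}N$ modulo $\K\one$. Since $\eta(\ddot v)=0$,
\[
 \nabla^2v(x,x)=dv(-3a_{xx})+g_{xx}\,\xi,\qquad \xi=8N-16\kappa\one .
\]
The vectors $\one$ and $\xi$ together with $T$ span $\cA$. So (N1) and (N2) hold at $\one$, with $A=-3a$ and $\mu_{\varphi(v)}=\varphi(\xi)$.

By \eqref{eq:move} the same holds at every point $X$. In the triple \eqref{eq:move} for this point, $N$ is replaced by $NX^{-4}$. Hence
\[
 \xi(X)=8NX^{-6}-16k(X)X^{-2}
\]
for a scalar function $k$ with $k(\one)=\kappa$. At $\one$ and modulo $\K\one$, this gives $d\xi(x)=-48Nx+32\kappa x=-48\,bx-16\kappa x$. On the other hand $d\xi(x)=-dv(Bx)=2Bx$ by \eqref{eq:AB}.
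\end{proof}

\noindent The next construction is a version over $\cA$ of the solution of Pinney's equation \cite{Pi} and of the $\mathfrak{sl}_2$ construction of the Smorodinsky--Winternitz integrals \cite{BH}. The use of the null cone follows \cite{KMS}.

\begin{lemma}\label{la:integrals}
Near $\one$, the pair $(g,\cV)$ is an abundant system. The map $X\mapsto[X^2]\in\mathbb P(\ker\ep)$ is a local diffeomorphism, and it sends every trajectory into a plane conic or a line.
\end{lemma}

\begin{proof}
Write $V=\frac12\ip q{X^{-2}}$ with $q\in\cA$. The equation of motion is $\ddot X=qX^{-3}+\lambda X+\lambda'NX^{-3}$ with scalar multipliers $\lambda,\lambda'$. Its scalar product with $X$ gives $\lambda'=-2H_V$. Hence
\[
 \ddot X=\hat q\,X^{-3}+\lambda X,\qquad \hat q=q-2H_V\,N,
\]
and $\hat q$ is constant along trajectories. The $\cA$-valued functions
\[
 e=X^2,\qquad h=X\dot X,\qquad f=\dot X^2+\hat q\,X^{-2}
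\]
on $TM$ satisfy
\begin{equation}\label{eq:sl2}
 \dot e=2h,\qquad \dot h=f+\lambda e,\qquad \dot f=2\lambda h .
\end{equation}
Therefore $F=h\cdot h-e\cdot f\in S^2\cA$ is an integral, where the dot now denotes the symmetric tensor product. Each component of $F$ is a quadratic form in $\dot X$ plus a function of $X$. The quadratic form does not depend on $q$, so it is a Killing tensor compatible with all of $\cV$.

Let $\pi:\cA\to T$ be the orthogonal projection, and put $F_T=\pi h\cdot\pi h-\pi e\cdot\pi f\in S^2T$. At $X=\one$ and $\dot X=x$ we have
\[
 \pi e=0,\qquad \pi h=x,\qquad \pi f=a_{xx}+\pi q .
\]
The functions $(\pi e,\pi h)$ are local coordinates on $TM$ there, and $dF_T=2x\cdot d(\pi h)-\pi f\cdot d(\pi e)$. Choose $x$ and $q$ so that $x$ and $\pi f$ are linearly independent. The image of $dF_T$ is then $x\cdot T+\pi f\cdot T$, which has dimension $2n-1$. So $H_V$ and $2n-2$ suitable components of $F_T$ have independent differentials at this point. By analyticity they are functionally independent. Thus $(g,\cV)$ is a system.

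At $X=\one$ we have $F_T=x\cdot x$, so the components of $F_T$ give $n(n+1)/2$ linearly independent compatible Killing tensors. There are no others. Indeed, by \eqref{eq:AB}, compatibility expresses $(\nabla_xK)_{yz}-(\nabla_yK)_{xz}$ linearly in $K$. Together with the Killing equation this expresses $\nabla K$ linearly in $K$, so $K$ is determined by its value at one point.

At $\one$, the differential of $X\mapsto[X^2]$ is $x\mapsto2x\in\ker\ep/\K\one$, which is bijective. By \eqref{eq:sl2}, the span of $e,h,f$ is constant along a trajectory. If its dimension is at most two, $[e]$ stays on a line. Otherwise the constant tensor $F$ is non-degenerate on this span, and $e$ is a null vector of the inverse quadratic form. Then $[e]$ stays on a conic.
\end{proof}

\subsection{Conclusion}

Lemma~\ref{la:integrals} proves Theorem~\ref{thm:nf}(i). In particular, Proposition~\ref{prop:structure} applies to a normal form and gives invariants $a',b',\kappa'$ at $\one$. By \eqref{eq:ab} and Lemma~\ref{la:modelAB}, we have $a'=a$ and $3b'+\kappa'g=3b+\kappa g$. Both $b$ and $b'$ satisfy \eqref{eq:S1}, so $\tr b'=\tr b$. Hence $\kappa'=\kappa$ and $b'=b$. Thus the invariants of the normal form at $\one$ are the datum of its triple.

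Now take any polynomially superintegrable non-degenerate family and any point $o$. Its invariants at $o$ form a datum, by \eqref{eq:S1}. Lemma~\ref{la:algebra} gives a pointed triple with this datum. By Proposition~\ref{prop:structure}, the germ at $o$ is isomorphic to the germ at $\one$ of the normal form of this triple. Isomorphic germs have isomorphic data, and therefore isomorphic triples. This proves Theorem~\ref{thm:nf}(ii).

Theorem~\ref{thm:abundant} now follows from Lemma~\ref{la:integrals} and from the fact that every section of the null cone of a flat space is conformally flat.\qed

\section{Proof of Theorems~\ref{thm:staeckel} and~\ref{thm:riem}, and of the corollaries}\label{sec:rest}

We use three elementary facts. An algebra is a product of local algebras, and the factors are orthogonal for every Frobenius form. Two Frobenius forms differ by multiplication with a unit. Finally, square roots of units lift modulo nilpotent elements. So over $\C$ every unit is a square, and over $\R$ a unit is a square if and only if it is positive under all homomorphisms $\cA\to\R$.

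\subsection{Proof of Theorem~\ref{thm:staeckel}}

By \eqref{eq:section}, the St\"ackel transform by $U=\eta'(X^{-2})$ replaces $\eta$ by $\eta'$ and keeps $\cA$ and $\ep$. By \eqref{eq:move}, moving the base point multiplies $\ep$ by the square of a unit. Together with Theorem~\ref{thm:nf}, this shows that the condition is necessary.

For the converse, fix $(\cA,\ep)$. To a unit $X$ with $\ep(X^2)=0$ assign the germ at $X$ of the normal form of $(\cA,\ep,\eta)$, for any $\eta$ with $\eta(X^{-2})=1$. By the preceding paragraph, its St\"ackel class is independent of $\eta$ and locally constant in $X$. By \eqref{eq:move} it depends only on $X^2$. Squaring is a local diffeomorphism of $\cA^\times$, so the class is a locally constant function on
\[
 \Sigma=\{\text{squares of units}\}\cap\ker\ep .
\]
If $\ep'\circ\psi=\ep(u^2\cdot)$, then $\one$ and $u^2$ lie in $\Sigma$ and give the two classes to be compared. It remains to show that $\Sigma$ is connected.

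A maximal ideal $\fm$ is non-zero because $\dim\cA\geq4$, and $\ker\ep$ contains no non-zero ideal. If $\cA/\fm=\C$, then $\fm\cap\ker\ep$ therefore has real codimension two in $\ker\ep$. The set $\Sigma$ is obtained by removing finitely many such subspaces from a convex open subset of $\ker\ep$. Hence it is connected.

Over $\C$, any two Frobenius forms on $\cA$ differ by the square of a unit. Also, $\ker\ep$ contains a unit $u$ by the preceding argument, and the Frobenius form $\ep(u\,\cdot)$ vanishes on $\one$. So every Frobenius algebra of dimension $n+2$ occurs in a pointed triple, and it gives exactly one class.\qed

\subsection{Proof of Theorem~\ref{thm:riem}}

We classify the pairs $(\cA,\ep)$ of signature $(n+1,1)$ up to squares of units. A local factor other than $\R$ is either $\C$ or contains a non-zero element of square zero. In both cases it is indefinite. Therefore $\cA=\R^k\times\cB$, where the form is positive on $\R^k$, and $\cB$ is local with exactly one negative direction. On $\R^k$ we normalize $\ep$ to the sum of the coordinates.

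If $\cB$ is a field, we can normalize $(\cB,\ep)$ to $(\R,-\mathrm{id})$ or to $(\C,\operatorname{Re})$. In the first case take for $\eta$ the coordinate of $\cB$. In the second take one of the coordinates of $\R^n$. Then \eqref{eq:nf} gives (A) and (B), respectively.

Otherwise $\cB$ has a maximal ideal $\fm\neq0$. Its orthogonal complement $\fm^\perp$ is the annihilator of $\fm$. It lies in $\fm$ and is totally isotropic, so it is a line. Thus $\cB/\fm=\R$, and $\fm/\fm^\perp$ is positive definite. Elements of $\fm$ act on this quotient by nilpotent self-adjoint operators, hence by zero. This shows $\fm^2\subset\fm^\perp$.

Choose $s\in\fm^\perp$ with $\ep(s)=1$. Then
\[
 \cB=\R\one\oplus\R^m\oplus\R s,\qquad yy'=(y,y')\,s\quad\text{for }y,y'\in\R^m,\qquad s\,\fm=0,
\]
where $(\cdot,\cdot)$ is the Euclidean product, $0\leq m\leq n$ and $k=n-m$. Up to the square of a unit, $\ep|_\cB$ is the coefficient of $s$. Take for $\eta$ the coefficient of $\one\in\cB$. For $X=(x,\one+y+\sigma s)$, the equation $\ep(X^2)=0$ reads $2\sigma=-|x|^2-|y|^2$. We obtain
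\[
 g=|dx|^2+|dy|^2,\qquad X^{-2}=\big(x_1^{-2},\dots,x_k^{-2},\ \one-2y+(4|y|^2+|x|^2)s\big).
\]
This is (C). The $n+3$ algebras found are pairwise non-isomorphic, so Theorem~\ref{thm:staeckel} completes the proof.\qed

\subsection{Proof of Corollary~\ref{cor:cc}}

If $\eta$ is a homomorphism, then near $\one$ the manifold $M$ is the section of the null cone by the hyperplane $\eta(X)=1$. Such a section has constant curvature. A homomorphism $\cA\to\K$ always exists over $\C$. If there is none over $\R$, then $-\one=j^2$ for some $j\in\cA$. Multiplication by $j$ reverses the sign of $\ip\cdot\cdot$, so the signature is neutral. The first statement now follows from Theorem~\ref{thm:staeckel}.

Conversely, let $n\geq3$ and let $g$ have constant curvature. The map $b\mapsto b\wedge g$ is injective for $n\geq3$. So \eqref{eq:S2} gives $b=b_0g$ for a function $b_0$, with $3b_0+4\kappa$ constant. By \eqref{eq:codB}, $3b_0+\kappa$ is constant too. Hence $c=b_0+\kappa$ is constant.

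At $\one$, Equation \eqref{eq:omega} gives $\gamma=0$. By \eqref{eq:L}, the vector $E=Y-b_0\one=N-c\one$ is annihilated by $T$. As $T$ generates $\cA$, the line $\K E$ is an ideal. By \eqref{eq:move}, $NX^{-4}-c\one$ likewise spans an ideal for every $X\in M$ near $\one$.

There are only finitely many one-dimensional ideals, since their orthogonal complements are maximal ideals. By continuity, $NX^{-4}-c\one\in\K E$. This means $c\,(X^{-4}-\one)\in\K E$ for all such $X$, which forces $c=0$. So $uN$ is a multiple of $N$ for every $u\in\cA$, and applying $\ep$ shows $uN=\eta(u)N$. Hence $\eta$ is a homomorphism.\qed

\subsection{Proof of Corollary~\ref{cor:limits}}

A complex algebra of dimension $d$ is \emph{smoothable} if its multiplication table is a limit of multiplication tables of algebras isomorphic to $\C^d$. The generic system on the sphere belongs to $\C^{n+2}$.

A system is a limit of the kind in question if and only if its algebra is smoothable. Necessity follows from the last statement of Lemma~\ref{la:algebra}. Conversely, let the product of $\cA$ be a limit of products isomorphic to $\C^{n+2}$. Their units converge to $\one$, so after linear changes tending to the identity we may assume that they equal $\one$. With $\ep$ and $\eta$ unchanged, all but finitely many of these products give pointed triples. Their data converge to the datum of $(\cA,\ep,\eta)$.

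Casnati, Jelisiejew and Notari \cite{CJN} proved that every complex Frobenius algebra of dimension at most $13$ is smoothable. This settles $n\leq11$. There is a non-smoothable Frobenius algebra $\cA_0$ of dimension $14$, with Hilbert function $(1,6,6,1)$; see \cite{Ia,CJN}. An idempotent $u$ persists under small deformations of the product, by the implicit function theorem, because $2u-\one$ is invertible. So the factors of a smoothable algebra are smoothable. Therefore $\cA_0\times\C^{n-12}$ is a non-smoothable Frobenius algebra of dimension $n+2$ for every $n\geq12$.\qed

\end{document}
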